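\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\I}{\mathbb I}
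\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\rG}{\mathrm G}
\newcommand{\rU}{\mathrm U}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gq}{\mathfrak q}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gn}{\mathfrak n}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\eord}{e_{\mathrm{ord}}}
\numberwithin{equation}{section}

\begin{document}
\title[The main conjecture for ordinary modular forms]
{On the cyclotomic main conjecture for ordinary modular forms with
arbitrary residual Galois representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime and let $f$ be a $p$-ordinary newform of weight
at least two, of any level and nebentypus. We prove that, after
inverting $p$, every branch of the cyclotomic $p$-adic $L$-function of
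$f$ generates the characteristic ideal of the dual Selmer group. The
residual representation may be reducible, may have small image, and may
be scalar at $p$.

On the analytic side, we show that the $p$-adic $L$-function divides the
denominator of a family of Eisenstein classes for $\GL_3$ over an
imaginary quadratic field. This denominator creates torsion in the
boundary cohomology of $\rU(3,3)$, which forces congruences with cusp
forms. On the algebraic side, these congruences give the divisibility
opposite to Kato's.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
After inverting $p$, the cyclotomic main conjecture for an ordinary
modular form is a statement in characteristic zero. Outside the CM case,
however, its known proofs depend on the shape of the residual
representation. We give a proof that works at one zero of the $p$-adic
$L$-function at a time and never uses the residual representation.

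\subsection{The cyclotomic main conjecture}
Fix an odd prime $p$ and an isomorphism $\overline\Q_p\simeq\C$. Put
$\Gamma=\Gal(\Q(\mu_{p^\infty})/\Q)$, and let
$\epsilon:\Gamma\simeq\Z_p^\times$ be the cyclotomic character. Let $f$
be a newform of weight $k\geq2$, of any level and nebentypus, which is
\emph{ordinary}: $a_p(f)$ is a $p$-adic unit. Let $E/\Q_p$ be a
sufficiently large finite extension, with ring of integers $\cO$. The
algebra $\Lambda=\cO[[\Gamma]]$ is a product of $p-1$ power series
rings, which we call its branches.

Let $V$ be the representation of $\rG_\Q$ over $E$ on which arithmetic
Frobenius at a good prime $\ell$ has trace $a_\ell(f)$. Its restriction
to $\rG_{\Q_p}$ has a stable line $V^+$ with unramified quotient $V^-$.
Choose a stable lattice $T$, with image $T^-$ in $V^-$. Greenberg's
Selmer group consists of the classes in $H^1(\Q(\mu_{p^\infty}),V/T)$
that are unramified away from $p$ and have unramified image in
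$V^-/T^-$ at $p$. Let $X(f)$ be its Pontryagin dual, with the action
$(\gamma x)(s)=x(\gamma s)$. Let $\cL(f)\in\Lambda[1/p]$ be the $p$-adic
$L$-function of \cite{MTT}; see \eqref{eq:interp}.

\begin{conj}[Main conjecture]\label{conj:main}
The $\Lambda$-module $X(f)$ is torsion, and
\[
 \Char_{\Lambda[1/p]}X(f)=\cL(f)\,\Lambda[1/p].
\]
\end{conj}

Kato \cite{Kato} proved that $X(f)$ is torsion and that its
characteristic ideal divides $\cL(f)$. Rubin \cite{Rubin} treated CM
forms. Skinner and Urban \cite{SU} proved the opposite divisibility by
means of Eisenstein series on $\rU(2,2)$. They assume that the residual
representation is irreducible and $p$-distinguished, and their
cyclotomic theorem also requires a self-dual branch and an auxiliary
ramified prime. For later refinements in the residually irreducible
setting, see \cite{Wan,BCS,Xu,HR26}.

The residually reducible case has been approached by different methods,
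each with its own restrictions; see Greenberg--Vatsal \cite{GV},
Bella\"iche--Pollack \cite{BP}, and Castella--Grossi--Skinner
\cite{CGS}. Our starting point is the work of Shih and Wang \cite{SW} on
forms whose residual representation is reducible and not
$p$-distinguished. They state Conjecture~\ref{conj:main} and prove it for
the members of level prime to $p$ of certain Eisenstein Hida families,
assuming that the cuspidal Hecke algebra is Gorenstein.

\subsection{Main results}
\begin{thm}\label{thm:main}
Conjecture~\ref{conj:main} holds for every odd prime $p$ and every
ordinary newform $f$ of weight $k\geq2$.
\end{thm}

In particular, the conclusion of \cite{SW} on the main conjecture in
higher weight needs neither the Gorenstein hypothesis nor a condition on
the level. The theorem also covers irreducible residual representations
that are scalar at $p$, such as those of exotic weight-one forms at
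irregular primes. A twist of $f$ by a Dirichlet character of conductor
prime to $p$ is again ordinary, so all Dirichlet twists are included.

\begin{cor}\label{cor:main}
Let $f$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item On every branch, the analytic and algebraic $\lambda$-invariants of
$f$ are equal. The integral main conjecture on a branch is equivalent to
the equality of the two $\mu$-invariants.
\item Suppose that $k$ is even and the level is prime to $p$. If $\psi$
is a finite-order character of $\Gamma$ and $L(f,\bar\psi,k/2)=0$, then
the Bloch--Kato Selmer group of $V\otimes\epsilon^{1-k/2}\psi^{-1}$ is
nonzero.
\end{enumerate}
\end{cor}

\begin{remark}
We do not prove the equality of the $\mu$-invariants. Thus
Theorem~\ref{thm:main} does not supersede the integral statements in the
works cited above.
\end{remark}

\subsection{Proof strategy and organization}
By continuity in a Hida family, it suffices to treat most members $f$ of
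odd weight. Fix an imaginary quadratic field $K$ in which $p$ splits,
and let $A$ be the completed local ring of $\Lambda[1/p]$ at a character
of $\Gamma$.

Section~\ref{sec:an} treats the analytic side. The form $f$ and the
tautological character of $\Gamma$ define a class with coefficients in
$A$ on one boundary face of the locally symmetric space of $\GL_{3/K}$.
We prove that a multiple of this class extends to the whole space only
if the multiplier is divisible by the $p$-adic $L$-function of $f$ over
$K$. Bounding the denominator of an Eisenstein class by a period is
Harder's idea \cite{Harder}; see also \cite{Berger}. Our period is the
Rankin--Selberg modular symbol of \cite{Mahnkopf,KMS,Januszewski}, and
the Eisenstein classes are of the kind studied in \cite{HaRa}.

This class has two constant terms, and the vanishing of one of them does
not give a congruence with cusp forms on $\GL_3$. The main new step, in
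Section~\ref{sec:cong}, is to view $\GL_{3/K}$ as a Levi subgroup of
$\rU(3,3)$. For a suitable ordering of the six characters at $p$, a
neighbouring face cancels the second constant term, while no face can
cancel the first. The denominator therefore survives as torsion in the
middle-degree cohomology of the boundary. By a theorem of A'Campo,
Hevesi, Thorne, and Whitmore \cite{AHTW}, the middle-degree cohomology
of the Shimura variety is torsion-free and maps onto that of the
boundary, so the torsion comes from cusp forms. This last deduction is
modelled on the degree-shifting argument of \cite{ACC}.

Section~\ref{sec:sel} turns the congruence into Selmer classes by the
method of Ribet and Wiles, in the form given by Bella\"iche and
Chenevier \cite{BC}. Section~\ref{sec:mc} combines the resulting bound
with Kato's and passes to arbitrary weight.

\section{\texorpdfstring{$p$-adic $L$-functions}{p-adic L-functions} and
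Eisenstein classes}\label{sec:an}
We enlarge $E$ without comment. Class field theory sends uniformizers to
geometric Frobenius elements. Thus $\epsilon$ corresponds to the adelic
absolute value, and every character of $\Gamma$, viewed on
$\Q_p^\times$, is trivial at $p$.

Fix a primitive cuspidal Hida family of tame level $N$, with normal
coefficient ring $\I$. Its \emph{members} are the newforms attached to
its arithmetic points of weight at least two. Fix an ordinary newform $g$
of weight $4$ and level $N_g$ prime to $p$, for example a CM form. Fix an
imaginary quadratic field $K$, with character $\varepsilon_K$, in which
$p=\gp\bar\gp$ splits and some prime not dividing $NN_g$ ramifies. Then
$g$ and all members have cuspidal base change to $K$, and their Galois
representations remain irreducible on $\rG_K$. Let $S$ be the set of
primes dividing $pNN_g\operatorname{disc}(K)$, and put
$S'=S\setminus\{p\}$.

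\subsection{\texorpdfstring{$p$-adic $L$-functions}{p-adic L-functions}}
Let $\alpha$ be the unit root of $f$ at $p$. For a character $\psi$ of
$\Gamma\simeq\Z_p^\times$ of conductor $p^n>1$ and $0\leq r\leq k-2$,
\begin{equation}\label{eq:interp}
 \cL(f)(\epsilon^r\psi)=
 \frac{r!\,p^{n(r+1)}}{\alpha^n\,\tau(\bar\psi)}\cdot
 \frac{L(f,\bar\psi,r+1)}{(-2\pi i)^r\,\Omega_f^\pm},
\end{equation}
where $\tau$ is the Gauss sum and the sign depends only on the branch.
Every branch of $\cL(f)$ is nonzero; for $k=2$ this is \cite{Rohrlich}.
Let $\cL^S(f)$ be obtained by removing the Euler factors at $S'$, and put
\[
 \cL^S(f/K)=\cL^S(f)\,\cL^S(f\otimes\varepsilon_K).
\]

Let $\psi$ run through the characters of large conductor $p^n$ in one
branch. Call a function of $\psi$ \emph{elementary} if a positive power
of it has the form $CB^n\psi(c)\tau(\psi)^r$, with
$B,C\in\overline\Q_p^\times$, $c\in\Z_p^\times$, and $r\in\Z$. These
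functions form a group. If $\mu$ is a fixed finite-order character of
$\Z_p^\times$, then $\tau(\psi\mu)/\tau(\psi)$ is a value of $\mu$ for
large $n$. Hence the local factors $\gamma(s,\psi^{\pm1}\mu)$ are
elementary for every fixed $s$ and smooth character $\mu$ of
$\Q_p^\times$. So are the factors multiplying the $L$-value in
\eqref{eq:interp}. The following lemma allows us to ignore them.

\begin{lemma}\label{lem:elementary}
Let $\Lambda_0$ be a branch and $F\in\Frac\Lambda_0$. If
$\psi\mapsto F(\psi)$ is elementary, then $F\in\Lambda_0[1/p]^\times$.
\end{lemma}
\begin{proof}
After taking a power and dividing by a group element, we may assume that
$F(\psi)=CB^n\tau(\psi)^r$ with $B,C\in E$. Choose
$\varsigma\in\rG_E$ acting on $\mu_{p^\infty}$ by an exponent $a$ of
infinite order. We have $F(\psi)^\varsigma=F(\psi^\varsigma)$ and
$\tau(\psi)^\varsigma=\psi^\varsigma(a)^{-1}\tau(\psi^\varsigma)$. Thus
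$\psi(a)^r=1$ for all $\psi$ of large conductor, and $r=0$. Writing
$\Lambda_0=\cO[[X]]$, we obtain $F((1+X)^a-1)=F(X)$. Expansion in powers
of $\log(1+X)$ shows that $F$ is constant.
\end{proof}

\subsection{Ordinary cohomology}\label{sec:ordcoh}
Let $G$ be a product of groups $\GL_{n/K}$ and quasi-split unitary groups
$\rU(n,n)$ for $K/\Q$. Then $G(\Q_p)$ is a product of general linear
groups; we use $\gp$ to identify $\rU(n,n)(\Q_p)$ with $\GL_{2n}(\Q_p)$.
Let $T_p$ be its diagonal torus, let $B_0=T_0N_0$ be the group of
integral points of the upper triangular Borel subgroup, and let $T^+$ be
the monoid of $t\in T_p$ with $tN_0t^{-1}\subset N_0$.

Write $X_G$ for the tower of locally symmetric spaces with hyperspecial
level outside $S$, sufficiently small level at $S'$, and varying level at
$p$. For a parabolic subgroup $P$, let $X_P$ be the corresponding open
face of the Borel--Serre boundary; it is homotopy equivalent to its
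closure. Let $Z$ be $X_G$, its boundary, a face, or a pair of such
spaces. For a finite $\cO$-algebra $R$, the direct limit of the cochains
of $Z$ is a complex $\widetilde C(Z,R)$ of smooth representations of
$G(\Q_p)$. Given a weight $\kappa:T_0\to R^\times$, put
\[
 H^i(Z,R)=\eord\Ext^i_{R[B_0]}\bigl(\kappa,\widetilde C(Z,R)\bigr),
\]
where $\eord$ is the ordinary projector for the operators
$U_t=\operatorname{cores}\circ\,t$, $t\in T^+$. \emph{Unless called
classical, cohomology of locally symmetric spaces will mean this
ordinary cohomology.} It is a module over the tensor product $\cH_G$ of
$\cO[T_p]$ with the spherical Hecke algebra away from $S$.

We use Hida theory in the form of \cite[\S6]{KT} and \cite[\S5.2]{ACC}.
There is a perfect complex $C(Z)$ over $\cO[[T_0]]$, with an action of
$\cH_G$ in the derived category, such that $H^i(Z,R)=H^i(C(Z)\otimes R)$.
This formula defines $H^i(Z,R)$ for every $\cO[[T_0]]$-algebra $R$.
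Suppose that $\kappa=\kappa^{\rm alg}\kappa^{\rm sm}$, where
$\kappa^{\rm sm}$ has finite order and $\kappa^{\rm alg}$ is the highest
weight of an algebraic representation $W$. The \emph{control theorem}
says that restriction to the highest weight line identifies the ordinary
$\kappa^{\rm sm}$-part of the classical cohomology of $W^\vee$ with
$H^i(Z,E)$. When $p$ is invertible in $R$, we may pass to the limit over
the levels at $S'$ and recover each level by taking invariants.

An \emph{eigensystem} is a character of $\cH_G$. We normalize the Galois
representation of an eigensystem for $\GL_n$ so that the trivial
representation corresponds to
$1\oplus\epsilon^{-1}\oplus\dots\oplus\epsilon^{1-n}$. For $\rU(n,n)$ we
use the same rule for $\GL_{2n}$ at the split primes. If $T_p$ acts by
$(\kappa_1,\kappa_2,\dots)$ on a general linear factor, its
\emph{refinement} is the ordered list $\delta_i=\kappa_i\epsilon^{1-i}$
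of characters of $\rG_{\Q_p}$. The refinement determines the weight. For
a Levi subgroup with blocks of sizes $n_1,\dots,n_s$, we twist the Galois
representation and the refinement of the $j$th block by
$\epsilon^{-n_{j+1}-\dots-n_s}$. Unnormalized induction then corresponds
to direct sum.

\begin{lemma}\label{lem:faces}
Let $P$ be a standard parabolic subgroup with Levi subgroup $M$. Let $Z$
be $X_M$ or one of its faces, and let $Z^G$ be the corresponding face of
$X_G$. Let $R$ be $E$ or a flat $\Lambda[1/p]$-algebra, with a weight
valued in $\cO$ or $\Lambda$. Then $H^i(Z^G,R)$ is the abutment of a
spectral sequence with initial terms
\[
 \Ind_{P(\Q_{S'})}^{G(\Q_{S'})}H^{i-d(w)}(Z,R).
\]
It is functorial in $Z$ and equivariant for the spherical Hecke algebra
of $M$. Here $w$ runs through the shuffles of the blocks of $M(\Q_p)$.
On the $w$-term, the refinement for $G$ is the $w$-shuffle of the
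refinement for $M$, and $d(w)$ is the number of pairs of entries from
different blocks that remain in the order of their blocks.
\end{lemma}
\begin{proof}
This is the calculation of \cite[\S3]{Hauseux} and \cite[\S5.3]{ACC},
which we recall for finite $R$. The fibres of the faces are towers of
nilmanifolds, whose higher cohomology vanishes in the limit. Thus
$\widetilde C(Z^G)$ is induced from $\widetilde C(Z)$. Filter the
induction at $p$ by Bruhat cells, represented by $w$ of minimal length
in their cosets. A strictly contracting $U_t$ moves any function of
compact support on a cell, after iteration, to one supported on
$P(\Q_p)wN_0$. By Shapiro's lemma, evaluation at $w$ identifies the
$N_0$-cohomology of these functions with the cohomology of
$wN_0w^{-1}\cap P$ in $\widetilde C(Z)$.

The intersection of this group with the unipotent radical of $P$ has
dimension $d(w)$ and acts trivially. The operator $U_t$ is nilpotent on
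its cohomology below the top degree. In the top degree it acts by
$\prod_a\epsilon(a(t))^{-1}$, where $a$ runs through the $d(w)$ roots
involved. With our normalizations this gives the stated refinement.
Finally, take inverse limits of these finite modules and extend scalars.
\end{proof}

\subsection{Eisenstein classes for \texorpdfstring{$\GL_3$}{GL(3)}}
\label{sec:eis}
Let $f$ be a member of odd weight $k=2m+1\geq7$. Let $\pi$ be the unitary
cuspidal representation of $\GL_2(\A_K)$ with
$L(s,\pi^\vee)=L(f/K,s+m)$. Fix a character $\xi_0:\Gamma\to\cO^\times$,
lying on the branch $\Lambda_0$. Let $A$ be the completion of
$\Lambda[1/p]$ at $\xi_0$. It is a discrete valuation ring with maximal
ideal $\gm_A$ and residue field $E$. Let $\bxi:\Gamma\to\Lambda^\times$
be the tautological character. For a character
$\eta:\Gamma\to\cO^\times$, define representations of $\rG_K$ by
\[
 \rho=V\otimes\eta,\qquad \chi=\bxi\eta .
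\]
Write $\rho^\pm$ for the local characters on $V^\pm\otimes\eta$. Their
values at $p\in\Q_p^\times$ are algebraic, and
\begin{equation}\label{eq:abs}
 |\rho^+(p)|=p^m,\qquad \chi(p)=1,\qquad |\rho^-(p)|=p^{-m}.
\end{equation}

Put $X=X_{\GL_{3/K}}$. Let $\lambda$ be the eigensystem with Galois
representation $\chi\oplus\rho$ and refinement $(\rho^+,\chi,\rho^-)$ at
both $\gp$ and $\bar\gp$. Let $\gn$ be the kernel of $\lambda$ modulo
$\gm_A$. Multiplication by a character of the determinant identifies the
cohomology groups for different $\eta$. In this section we may therefore
take $\eta=\epsilon^{-m-1}$. For $\psi$ of finite order, the
specialization $\lambda_\psi$ of $\lambda$ at $\epsilon^m\psi$ then
belongs to the tempered representation
\[
 \Pi_\psi=\Ind_{P_{1,2}}^{\GL_3}(\psi\boxtimes\pi)
 \qquad\text{(normalized induction)},
\]
and $\kappa^{\rm alg}=(m-1,0,1-m)$ at both primes.

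\begin{lemma}\label{lem:gl3faces}
The cohomology of the Borel face vanishes at $\gn$. For $P=P_{1,2}$ or
$P_{2,1}$, the module $H^i(X_P,A)_\gn$ is free at each level and is zero
unless $i=3,4$. The Hecke algebra of the Levi subgroup acts on it through
the blocks $(\chi\mid\rho)$ or $(\rho\mid\chi)$, respectively. Moreover,
\begin{equation}\label{eq:face}
 H^3(X_{P_{1,2}},A)_\gn\simeq
 \bigotimes_{v\mid S'}\Ind_{P_{1,2}(K_v)}^{\GL_3(K_v)}
 \bigl(\bxi\epsilon^{-m}\boxtimes\pi_v\bigr).
\end{equation}
\end{lemma}
\begin{proof}
All eigensystems in the cohomology of these Levi subgroups have Galois
representations \cite[Theorem~V.4.1 and Remark~V.4.6]{Scholze}. Since
$\rho$ is irreducible, none for the torus lies over $\gn$, and the blocks
for $P$ are as stated modulo $\gm_A$. By \eqref{eq:abs}, only one shuffle
contributes in Lemma~\ref{lem:faces}. It puts $\chi$ in the middle at
both primes, so $d(w)=2$. The $\GL_1$-factor contributes a free module of
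rank one. The $\GL_2$-factor has constant classical weight, and
contributes one copy of $\bigotimes_{v\mid S'}\pi_v$ in each of the
degrees $1$ and $2$.
\end{proof}

We now choose a vector in \eqref{eq:face}. Let $N'\simeq\mathbb G_a^2$
be the unipotent radical of $P_{2,1}$. Let $w_1$ be the permutation
matrix with $w_1\diag(h,a)w_1^{-1}=\diag(a,h)$ for $h\in\GL_2$. For
$v\mid S'$, let $\varpi_v$ be a uniformizer and $q_v$ its norm. Choose
$c\geq1$, independently of $f$, bounding the conductor exponents of
$\pi_v$ and of the base change of $g$. Put
$\Omega_v=(0,1)+\varpi_v^c\cO_{K_v}^2$, and let $\varphi_v$ be the
Schwartz function on $N'(K_v)$ with Fourier transform
\[
 \widehat\varphi_v=\mathbf 1_{\Omega_v}-q_v^2\,\mathbf 1_{\varpi_v\Omega_v}.
\]
Thus
\begin{equation}\label{eq:vanish0}
 \varphi_v(0)=\widehat\varphi_v(0)=0.
\end{equation}
Let $e_v\in\pi_v$ be a newvector. Define $\phi_v$ to be the section
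supported on $P_{1,2}w_1N'$ with $\phi_v(w_1n)=\varphi_v(n)e_v$, and put
\[
 x=\bigotimes_{v\mid S'}\phi_v\in H^3(X_{P_{1,2}},A)_\gn.
\]
It is fixed by an open subgroup that is independent of $f$. We use this
level for the rest of the section.

\begin{lemma}\label{lem:generic}
For all but finitely many $f$, the image of
$H^3_c(X,\Lambda)\to H^3(X,\Lambda)$ is a torsion $\Lambda$-module.
\end{lemma}
\begin{proof}
After twisting to $\eta=1$, the weight is a specialization of a weight
valued in $\I[[\Gamma]]$. Consider the points $(f,\epsilon^j\psi)$ with
$0<j<k-1$ and $2j\neq k-1$. Their weights are classical, of Hodge--Tate
type $(k-1,j,0)$ at both primes, and hence are not conjugate self-dual up
to twist. Interior cohomology vanishes at such weights
\cite[II.6.12]{BW}. These points are Zariski dense in every branch of
$\I[[\Gamma]]$. By generic freeness, the map is therefore zero on all
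fibres outside the zero locus of a non-zero-divisor of $\I[[\Gamma]]$.
This element remains a non-zero-divisor at all but finitely many $f$.
\end{proof}

Call a member $f$ \emph{admissible} if it has odd weight at least $7$ and
satisfies the conclusion of Lemma~\ref{lem:generic}. The goal of this
section is the following bound.

\begin{thm}[Denominator of the Eisenstein class]\label{thm:denominator}
Let $f$ be admissible. For all $\xi_0$ and $\eta$, the ideal
\[
 \mathfrak a=\bigl\{a\in A:\ ax\text{ lies in the image of }
 \res:H^3(X,A)_\gn\to H^3(X_{P_{1,2}},A)_\gn\bigr\}
\]
is nonzero and is contained in $\cL^S(f/K)A$.
\end{thm}

By averaging, $\mathfrak a$ does not change if the level at $S'$ is
shrunk.

\begin{lemma}\label{lem:family}
If $f$ is admissible, the map $\res$ becomes an isomorphism over
$\Frac A$. The class $\cE=\res^{-1}(x)$ is defined over
$\Frac\Lambda_0$.
\end{lemma}
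\begin{proof}
By admissibility, every eigensystem in $H^3(X,A)_\gn\otimes\Frac A$
occurs in the boundary, and so equals $\lambda$ by
Lemma~\ref{lem:gl3faces}. It suffices to show that $\res$ is an
isomorphism on the generalized $\lambda$-eigenspaces over
$\Frac\Lambda_0$. This can be checked after specialization at almost all
$\epsilon^m\psi$.

The Eisenstein series for $\Pi_\psi$ are holomorphic, since their
parameter is on the unitary axis. By Franke's theorem \cite{Franke,FS},
the generalized $\lambda_\psi$-eigenspace in classical cohomology is
computed by these series and their derivatives. In degree $3$ it is one
copy of the finite part of $\Pi_\psi$, represented by the series
themselves paired with a generator $\omega_\infty$ of the degree $3$
relative Lie algebra cohomology of $\Pi_{\psi,\infty}$. The parabolic
subgroup $P_{1,2}$ is not self-associate, so the constant term along it
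is the inducing section. Hence $\res$ is an isomorphism.
\end{proof}

We need the specializations $\cE_\psi$ explicitly. For $v\mid p$, let
$\mu^\pm$ be the smooth parts of $V^\pm\otimes\epsilon^{-m}$. They are
unitary, and $\pi_v$ is induced from them. Let $I_v$ be the principal
series induced from $(\mu^+,\psi,\mu^-)$ on the \emph{lower} Borel
subgroup $\bar B$. Let $\phi^\circ_v\in I_v$ be supported on
$\bar BN_0$ and equal to $1$ on $N_0$; here and in other local
calculations we keep the same names for the factors at $v$. This is the
ordinary vector. Translation by the long Weyl element identifies $I_v$
with $\Ind(\mu^-,\psi,\mu^+)$ for the upper Borel subgroup. The standard
intertwining operator for the first simple reflection $s_1$ then gives,
for $\psi$ of large conductor, an isomorphism
\[
 J_v:I_v\longrightarrow\Ind(\psi,\mu^-,\mu^+)=\Pi_{\psi,v}.
\]
Put $\phi_v=J_v\phi_v^\circ$. From the identity
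$s_1n_{12}(a)s_2n_{23}(b)s_1=s_1s_2s_1n_{23}(a)n_{13}(b)$ for the root
subgroups, we see that $\phi_v(s_1)\in\pi_v$ is, up to sign, the
normalized ordinary vector of $\Ind(\mu^-,\mu^+)$. In particular, it is
independent of $\psi$ in the branch.

The isomorphism \eqref{eq:face} is obtained by evaluation at $s_1$ at
both primes, and it commutes with multiplication by $\psi$ as a function
on the $\GL_1$-factor. Consequently, up to a nonzero constant independent
of $\psi$, the class $\cE_\psi$ is represented by $\omega_\infty$ and the
Eisenstein series of $\bigotimes_v\phi_v$, where $\phi_v$ is the
normalized spherical vector outside $S$.

\subsection{The modular symbol}
Embed $H=\GL_{2/K}$ in $\GL_{3/K}$ by $h\mapsto\diag(h,1)$, and put
$Y=X_H$. Since no branch of $\cL^S(g/K)$ vanishes, we can choose a
finite-order character $\psi_1$ of $\Gamma$ with
\begin{equation}\label{eq:aux}
 \cL^S(g/K)(\xi_0\epsilon^{2-m}\psi_1)\neq0.
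\end{equation}
Let $\sigma$ be the unitary cuspidal representation of $H(\A)$ with
$L(s,\sigma)=L(g/K,\bar\psi_1,s+\frac32)$. Then
$\sigma^\vee|\det|^{-1}$ contributes to the ordinary cohomology
$H^2(Y,E)$, in a weight $\nu$ with $\nu^{\rm alg}=(0,-2)$ at both primes.
This weight interlaces $\kappa^{\rm alg}$, since $m\geq3$.

Fix one place $v_0\mid S'$. For $P=P_{2,1}$ and for its opposite
$P=w_1^{-1}P_{1,2}w_1$, take those components of $X_P$ whose
$v_0$-coordinate is represented by an element of $P(K_{v_0})$. Let
$\partial'$ be their union and $X'=X\cup\partial'$. The rays
$\diag(y,y,1)$, $0<y<\infty$, form an oriented line bundle over $Y$ that
maps to $X$, with both ends converging in $\partial'$. Integration along
the rays gives an $H(\Q_p)$-equivariant map
\begin{equation}\label{eq:rays}
 \widetilde C(X',\partial';R)\longrightarrow\widetilde C(Y,R)[-1].
\end{equation}

By \eqref{eq:vanish0}, the constant terms of our Eisenstein series vanish
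on $\partial'$. Thus the form representing $\cE_\psi$ decreases rapidly
there and defines a relative class, and $\cE$ restricts to zero on
$\partial'$. By Lemma~\ref{lem:gl3faces},
\begin{equation}\label{eq:relative}
 H^3(X',\partial';A)_\gn=\ker\bigl(H^3(X,A)_\gn\to H^3(\partial',A)_\gn\bigr),
\end{equation}
and the same holds for the specializations at $\lambda_\psi$. We may
therefore regard $\cE$ as a relative class, whose specializations are
the relative classes just described.

Let $B_{H,0}=B_0\cap H(\Q_p)$. It acts on $N_0=B_0/T_0$. Let $u\in N_0$
be the element $(1,1)$ of $N'$ at both primes. Its orbit is free, open,
and compact. Define a continuous function $\Phi:N_0\to\Lambda_0$,
supported on this orbit, by
\[
 \Phi(b\cdot u)=\kappa(b)\nu(b)^{-1}\qquad(b\in B_{H,0}).
\]
Let $R$ be a finite quotient of $\Lambda_0$, and let
$y\in H^3(X',\partial';R)$. Shapiro's lemma gives classes
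\[
 tU_t^{-1}y\in\Ext^3_{R[B_0]}
 \bigl(\kappa\otimes C(N_0/tN_0t^{-1},R),\,\widetilde C(X',\partial';R)\bigr)
 \qquad(t\in T^+),
\]
where $C(-,R)$ denotes functions. They are compatible as $t$ varies, by
the definition of $U_t$. For sufficiently contracting $t$, the function
$\Phi$ is a $B_{H,0}$-homomorphism
$\nu\to\kappa\otimes C(N_0/tN_0t^{-1},R)$. Pull back along it, apply
\eqref{eq:rays}, and take the ordinary part for $H$. In the limit over
$R$, we obtain a map
\begin{equation}\label{eq:ms}
 H^3(X',\partial';\Lambda_0)\longrightarrow H^2(Y,\cO)\otimes\Lambda_0
\end{equation}
that commutes with specialization; the weight on $Y$ is the constant
weight $\nu$. Finally, pair with a fixed compactly supported class of
degree one belonging to $\sigma|\det|$. We take its components away from
$p$ to be newvectors, and its component at $p$ to pair nontrivially with
the ordinary line. The result is a linear form
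\[
 \Per:H^3(X',\partial';\Lambda_0)\longrightarrow\Lambda_0[1/p].
\]

We record what \eqref{eq:ms} does at $\epsilon^m\psi$. There
$\Phi=\Phi^{\rm alg}\Phi^{\rm sm}$, with $\Phi^{\rm sm}$ locally constant
and $\Phi^{\rm alg}$ a monomial. Let $w^*$ be the projection of $W$ onto
its highest weight line. By interlacing, $W|_H$ contains the
representation $W_H$ of highest weight $\nu^{\rm alg}$ once, and
$\Phi^{\rm alg}(n)=w^*(n^{-1}w_H)$ for a highest weight vector $w_H$ of
$W_H$. As $t$ becomes more contracting, $\kappa^{\rm alg}(t)t^{-1}$
converges on $W$ to $w^*$. Comparing modulo each power of $p$, we see
that under the control theorem \eqref{eq:ms} becomes the following
operation on a classical ordinary class $y$. Form
\begin{equation}\label{eq:classical}
 \sum_{n\in N_0/tN_0t^{-1}}\Phi^{\rm sm}(n)\,nt\,U_t^{-1}y,
\end{equation}
apply $W^\vee\to W_H^\vee$, integrate along the rays, and take the
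ordinary part.

\begin{prop}\label{prop:period}
Up to an elementary function of $\psi$,
\[
 \Per(\cE)(\epsilon^m\psi)=
 \frac{L^S(\frac32,\psi\times\sigma)}{L^S(1,\psi\times\pi^\vee)}.
\]
\end{prop}
\begin{proof}
The operation \eqref{eq:classical} replaces $\phi_v^\circ$, for
$v\mid p$, by the section $\phi_v^\Phi$ supported on $\bar BN_0$ with
$\phi_v^\Phi(n)=\Phi_v^{\rm sm}(n^{-1})$. Thus the left side is a fixed
linear combination of integrals
\[
 \int_{H(\Q)\backslash H(\A)}
 \mathrm{Eis}(h)\,\varphi_\sigma(h)\,|\det h|^{s-1/2}\,dh
 \qquad(\varphi_\sigma\in\sigma)
\]
at $s=\frac32$. By \eqref{eq:vanish0}, the constant terms of the
Eisenstein series $\mathrm{Eis}$ along $P_{2,1}$ and its opposite vanish
on $H(\A)$. The usual estimate for an automorphic form minus its constant
term \cite[I.2.10]{MW}, together with the rapid decay of
$\varphi_\sigma$, shows that the integral converges for all $s$. It
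unfolds as for a cusp form: the constant term along $N'$ is zero, and the
other degenerate Fourier terms are orthogonal to $\varphi_\sigma$. We
obtain the product of the local Rankin--Selberg integrals of the Jacquet
integrals of our sections.

Outside $S$, the Casselman--Shalika formula gives
\[
 \frac{L^S(\frac32,\pi\times\sigma)\,L^S(\frac32,\psi\times\sigma)}
 {L^S(1,\psi\times\pi^\vee)}.
\]
The first factor is a nonzero constant, since its Euler product converges
absolutely. The archimedean factor is independent of $\psi$. It is the
pairing induced by the Rankin--Selberg integral on the bottom-degree
cohomology of the essentially tempered representations of $\GL_3(\C)$ and
$\GL_2(\C)$ with interlacing weights, and this pairing is nonzero by
Sun's theorem \cite{Sun}.

For $v\mid S'$, the Whittaker function of $\phi_v$ restricts to
$\GL_2(K_v)$ as
\[
 |\det h|^{1/2}\,W_{e_v}(h)\,\widehat\varphi_v((0,1)h),
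\]
which does not involve $\psi$. The term $\mathbf 1_{\Omega_v}$ contributes
a volume times the Dirichlet series formed from the Whittaker
coefficients of the two newvectors. This is a quotient of Euler factors,
nonzero at $\frac32$ by temperedness. The second term multiplies it by
$1-q_v^{-1}\omega_\pi\omega_\sigma(\varpi_v)$, which is nonzero because
the central characters are unitary.

Now let $v\mid p$. The Jacquet integrals on $I_v$ and $\Pi_{\psi,v}$
differ under $J_v$ by a rank-one local coefficient. Up to sign and
inversion, this is the Tate factor $\gamma(0,\mu^-\psi^{-1})$
\cite{Shahidi}, which is elementary. So we may work in $I_v$. The
Rankin--Selberg integral is a map $I_v\to\sigma_v^\vee|\det|^{-1}$, and
we need the component of the image of $\phi_v^\Phi$ along the ordinary
character of the Jacquet module. Write $\sigma_v$ as the principal series
induced from $(\mu'_1,\mu'_2)$ on the lower Borel subgroup. We order
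these characters so that the component in question is evaluation at the
point of the flag variety fixed by the upper Borel subgroup $B_H$.

Li, Liu, Su, and Sun \cite[Theorem~1.6(b)]{LLSS} prove that the integral
of two sections over the open $H$-orbit in the product of the two flag
varieties equals their Rankin--Selberg integral multiplied by
\[
 \pm\gamma(s,\mu^+\mu_1')\,\gamma(s,\mu^+\mu_2')\,\gamma(s,\psi\mu_1').
\]
We apply this to $\phi_v^\Phi$ and a section of $\sigma_v$ concentrated
near the fixed point. Their product has compact support in the open
orbit, so the identity extends from $0<\Re s<1$ to $s=\frac32$. There the
displayed factor is finite, nonzero, and elementary. The orbit integral
becomes an integral of $\phi_v^\Phi$ over the open $B_H$-orbit. This
section is supported on $\bar Bu^{-1}B_{H,0}$, and by the choice of $\nu$
the integrand is constant on its support. The integral is thus a nonzero
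constant times a value of $\psi$ coming from the choice of base point.
It is elementary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:denominator}]
The ideal $\mathfrak a$ is nonzero by Lemma~\ref{lem:family}. We have
\[
 L^S(1,\psi\times\pi^\vee)=L^S(f/K,\bar\psi,m+1),\qquad
 L^S(\tfrac32,\psi\times\sigma)=L^S(g/K,\bar\psi\bar\psi_1,3).
\]
Proposition~\ref{prop:period}, the interpolation formula
\eqref{eq:interp}, and Lemma~\ref{lem:elementary} show that
\[
 \Per(\cE)(\xi)=\frac{\cL^S(g/K)(\xi\epsilon^{2-m}\psi_1)}{\cL^S(f/K)(\xi)}
\]
up to a unit of $\Lambda_0[1/p]$. By \eqref{eq:aux}, the numerator is a
unit of $A$.

Suppose that $\res(y)=ax$ with $y\in H^3(X,A)_\gn$. Then $y=a\cE$ modulo
torsion. The restriction of $y$ to $\partial'$ is therefore torsion, and
is zero by Lemma~\ref{lem:gl3faces}. By \eqref{eq:relative}, $y$ is a
relative class. Hence $a\Per(\cE)=\Per(y)$ lies in $A$, and
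$\cL^S(f/K)$ divides $a$.
\end{proof}

\section{Congruences with cusp forms}\label{sec:cong}
We keep an admissible member $f$ and the character $\xi_0$, and now let
$\eta$ vary. Put $G=\rU(3,3)$; the space $X_G$ has complex dimension $9$.
For a representation $r$ of $\rG_K$, put
$r^*=r^{c,\vee}\otimes\epsilon^{-5}$, where $c$ is complex conjugation.
Let $\rho^{*+}$ and $\rho^{*-}$ be the characters on the ordinary line
and quotient of $\rho^*$. Let $\lambda_G:\cH_G\to A$ be the eigensystem
induced from $\chi\oplus\rho$ on the Siegel Levi subgroup. Its Galois
representation is $\chi\oplus\rho\oplus\chi^*\oplus\rho^*$, and we give
it the refinement
\begin{equation}\label{eq:order}
 (\delta_1,\dots,\delta_6)=(\rho^+,\rho^{*+},\chi,\chi^*,\rho^{*-},\rho^-).
\end{equation}
Let $\gm$ be its kernel modulo $\gm_A$. Reversing \eqref{eq:order} and
applying $*$ gives the corresponding list at $\bar\gp$:
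\begin{equation}\label{eq:orderbar}
 (\delta_6^*,\dots,\delta_1^*)=(\rho^{*+},\rho^+,\chi,\chi^*,\rho^-,\rho^{*-}).
\end{equation}

We choose $\eta$ so that the following conditions hold modulo $\gm_A$.
\begin{enumerate}
\item[(a)] For $i\neq j$, both $\delta_i\delta_j^{-1}$ and
$\delta_i\delta_j^{-1}\epsilon^{-1}$ have infinite order.
\item[(b)] Two sublists of \eqref{eq:order} with the same length and the
same product have the same number of starred entries.
\end{enumerate}
For two unstarred or two starred entries, (a) follows from
\eqref{eq:abs}. Each remaining condition involves a nonzero power of
$\eta$. Thus only countably many $\eta$ are excluded.

\subsection{Vanishing outside the middle degree}
\begin{thm}[{A'Campo--Hevesi--Thorne--Whitmore \cite[\S2.2]{AHTW}}]
\label{thm:ahtw}
Let $n\geq2$, and let $\ell\neq p$ split in $K$. Let $\Delta_\ell$ be the
spherical Hecke operator for $\rU(n,n)(\Q_\ell)\simeq\GL_{2n}(\Q_\ell)$
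with Satake transform $\prod_{i\neq j}(X_iX_j^{-1}-\ell)$. There are
integers $M,r\geq1$, depending only on $n$ and $\ell$, such that
$M\Delta_\ell^r$ annihilates the classical cohomology of $X_{\rU(n,n)}$
with coefficients in $\cO/p^a$ in degrees less than $n^2$. This holds for
every $a$ and every neat product level that is hyperspecial at $\ell$.
\end{thm}

The theorem is stated there for the similitude group, whose Shimura
variety contains $X_{\rU(n,n)}$ as a union of components. It is a
quantitative form of results of Caraiani--Scholze and Koshikawa
\cite{CS,Koshikawa}. Its uniformity is what lets us avoid residual
hypotheses.

\begin{cor}\label{cor:vanishing}
We have $H^i(X_G,E)_\gm=0$ for $i<9$ and $H^i_c(X_G,E)_\gm=0$ for $i>9$.
Likewise, $H^i(X_{\rU(2,2)},E)$ vanishes for $i<4$ at any eigensystem
whose Galois representation is a twist of $\rho\oplus\rho^*$.
\end{cor}
\begin{proof}
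By (a), some $\varsigma\in\rG_{K_\gp}$ satisfies
$\delta_i(\varsigma)\neq\epsilon(\varsigma)\delta_j(\varsigma)$ modulo
$\gm_A$ for all $i\neq j$. Chebotarev's theorem then gives a split prime
$\ell\notin S$ with $\Delta_\ell\notin\gm$. By the Hochschild--Serre
spectral sequence, $(M\Delta_\ell^r)^9$ annihilates the cohomology of the
rank-one local systems $(\cO/p^a)(\kappa^{\pm1})$ in degrees less than
$9$. The operator $\Delta_\ell$ is self-adjoint, so Poincar\'e duality
gives the same statement for compact supports in degrees greater than
$9$. Pass to the limit over $a$ and invert $p$. The proof for $\rU(2,2)$
is the same.
\end{proof}

\subsection{Torsion in the boundary}
\begin{prop}\label{prop:torsion}
For a sufficiently small level at $S'$, the module
$H^9(\partial X_G,A)_\gm$ contains a torsion element on which $\cH_G$
acts through $\lambda_G$ and whose annihilator is contained in
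$\cL^S(f/K)A$.
\end{prop}
\begin{proof}
Let $P_i$ be the standard maximal parabolic subgroup with Levi subgroup
$\GL_{i/K}\times\rU(3-i,3-i)$, and put $P_{ij}=P_i\cap P_j$. The Borel
face contributes only sums of characters, so its cohomology vanishes at
$\gm$. The Mayer--Vietoris spectral sequence for the three closed maximal
faces therefore gives an injection
\begin{equation}\label{eq:MV}
 \operatorname{coker}\Bigl(\bigoplus_iH^8(X_{P_i},A)_\gm\to
 \bigoplus_{i<j}H^8(X_{P_{ij}},A)_\gm\Bigr)
 \hookrightarrow H^9(\partial X_G,A)_\gm.
\end{equation}

We decompose the terms under the Hecke algebras of the Levi subgroups.
Let $\gm_P$ be the maximal ideal defined by \eqref{eq:order} and the
following blocks.
\[
\begin{array}{c|c|c}
 P&\text{blocks}&d(w)\\ \hline
 P_1&(\chi\mid\rho\oplus\rho^*\mid\chi^*)&5\\
 P_2&(\rho\mid\chi\oplus\chi^*\mid\rho^*)&6\\
 P_3&(\chi\oplus\rho\mid\chi^*\oplus\rho^*)&5\\
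 P_{13}&(\chi\mid\rho\mid\rho^*\mid\chi^*)&7\\
 P_{23}&(\rho\mid\chi\mid\chi^*\mid\rho^*)&7
\end{array}
\]
The centre of each general linear factor acts through a global
character. So the product of the entries assigned to its block must be
the determinant of the corresponding Galois representation. By (a) and
(b), only one shuffle $w$ in Lemma~\ref{lem:faces} contributes at
$\gm_P$, namely the one indicated by the notation. The last column is
read off from \eqref{eq:order}. We obtain three facts.

First, $H^8(X_{P_3},A)_{\gm_{P_3}}$ is induced from $H^3(X,A)_\gn$. Its
restriction maps to $X_{P_{13}}$ and $X_{P_{23}}$ are induced from those
of $X$ to $X_{P_{1,2}}$ and $X_{P_{2,1}}$. By Lemma~\ref{lem:gl3faces},
they land in the $\gm_{P_{13}}$- and $\gm_{P_{23}}$-components.

Second, $H^8(X_{P_1},A)_{\gm_{P_1}}=0$. Indeed, it is induced from degree
$3$ cohomology of $\GL_{1/K}\times\rU(2,2)$, which vanishes by
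Corollary~\ref{cor:vanishing} and Nakayama's lemma.

Third, every class in $H^8(X_{P_{23}},A)_{\gm_{P_{23}}}$ is the
restriction of a class in $H^8(X_{P_2},A)_{\gm_{P_2}}$ that vanishes on
$X_{P_{12}}$. Indeed, the former group is induced from a summand of
\[
 H^1(X_{\GL_{2/K}},E)\otimes H^1(\partial X_{\rU(1,1)},A).
\]
The restriction map from $H^1(X_{\rU(1,1)},A)$ to the boundary is onto,
because $H^2_c$ of this curve has no ordinary part: $U_p$ acts on it as
$p$ times an automorphism. The cohomology of $X_{P_{12}}$ vanishes at
$\gm_{P_2}$ because $\rho$ is irreducible.

Now choose $\tilde x\in H^8(X_{P_{13}},A)_{\gm_{P_{13}}}$ as a function
in the induced module with $\tilde x(1)=x$, all of whose values are zero
or translates of $x$. Shrink the level so that it fixes $\tilde x$. The
algebra $\cH_G$ acts on $\tilde x$ through $\lambda_G$. Suppose that
$a\tilde x$ is zero in the cokernel in \eqref{eq:MV}. Project to the
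$\gm_{P_{13}}$-component. By the second fact only $P_3$ contributes, and
by the first fact $a\in\mathfrak a$. Conversely, if $a\in\mathfrak a$,
then $a\tilde x$ is the restriction of a class on $X_{P_3}$. By the third
fact, the restriction of this class to $X_{P_{23}}$ is cancelled by a
class on $X_{P_2}$. Thus the image of $\tilde x$ in
$H^9(\partial X_G,A)_\gm$ has annihilator $\mathfrak a$, and
Theorem~\ref{thm:denominator} applies.
\end{proof}

\subsection{The cuspidal Hecke algebra}
Fix the level just chosen, and put $\Lambda_G=\cO[[T_0]]$. Let $\T^\circ$
be the $\Lambda_G$-algebra generated by $\cH_G$ acting on the maximal
torsion-free quotient of the image of
\[
 H^9_c(X_G,\Lambda_G)\longrightarrow H^9(X_G,\Lambda_G).
\]
It is finite and torsion-free over $\Lambda_G$. Let
$\tilde\delta_1,\dots,\tilde\delta_6$ be its universal refinement. Let
$\rG_{K,S}$ be the Galois group of the maximal extension of $K$
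unramified outside $S$.

\begin{prop}\label{prop:hecke}
The ring $\T^\circ$ is reduced. Each of its components contains points
attached to cuspidal automorphic representations whose weights are
arbitrarily far from the walls. There is a continuous six-dimensional
pseudocharacter $D:\rG_{K,S}\to\T^\circ$ matching the Hecke operators at
the split primes outside $S$. The algebra
$\cR=\T^\circ[\rG_{K,S}]/\ker D$ is finite over $\T^\circ$, the map
$\rG_{K,S}\to\cR$ is continuous, and in $\cR$ we have
\begin{equation}\label{eq:ordinary}
 \bigl(\varsigma_1-\tilde\delta_1(\varsigma_1)\bigr)\cdots
 \bigl(\varsigma_6-\tilde\delta_6(\varsigma_6)\bigr)=0
 \qquad(\varsigma_i\in\rG_{K_\gp}).
\end{equation}
The same identity holds at $\bar\gp$ for
$(\tilde\delta_6^*,\dots,\tilde\delta_1^*)$.
\end{prop}
\begin{proof}
Away from a divisor in weight space, the image defining $\T^\circ$ is
free and commutes with specialization. Regular algebraic weights outside
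this divisor are Zariski dense, even if we require them to be far from
the walls. At such a weight, interior cohomology is cuspidal. The
spherical operators act semisimply on it. So does $T_p$ on its ordinary
part, since the inducing characters at $p$ have distinct slopes. This
proves the first two assertions.

By \cite[Theorem~2.3.3]{ACC}, each of these cusp forms has a Galois
representation that is unramified outside $S$ and satisfies
local--global compatibility at $\gp$ and $\bar\gp$. By weak
admissibility, it is upper triangular there with the stated diagonal
characters; compare \cite[\S5.4]{ACC}. The compact ring $\T^\circ$ embeds
in the product of the residue fields of these points, so Chebotarev's
theorem gives $D$. The left side of \eqref{eq:ordinary} vanishes in each
of these representations, and hence lies in $\ker D$. Finally, choose
finitely many $\varsigma_i\in\rG_{K,S}$ spanning $\cR$ over the total
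ring of fractions of $\T^\circ$. The map
$y\mapsto(D(y\varsigma_i))_i$ embeds $\cR$ in a finite free
$\T^\circ$-module, which gives finiteness and continuity.
\end{proof}

Let $R$ be the completion of $\Lambda_G[1/p]$ at the weight of $\gm$, and
put $\T=(\T^\circ\otimes_{\Lambda_G}R)_\gm$. If it is nonzero, this is a
complete local ring with residue field $E$. It is reduced because
$\T^\circ$ is reduced and excellent.

\begin{thm}[Eisenstein congruence]\label{thm:congruence}
Let $e=\ord_{\xi_0}\cL^S(f/K)$. Then $\lambda_G$ induces a surjection
$\T\to A/\gm_A^e$.
\end{thm}
\begin{proof}
Let $C_c$ and $C$ be the $\gm$-summands of the perfect complexes over $R$
computing the cohomology of $X_G$ with and without compact support. By
Corollary~\ref{cor:vanishing}, they are represented by complexes of free
modules in degrees $\leq9$ and $\geq9$, respectively. In particular,
$H^9(C)$ is torsion-free, so $\T$ is the algebra acting on the image of
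$H^9(C_c)\to H^9(C)$. Also, a morphism $C_c\to C$ in the derived category
is determined by its effect on $H^9$.

Let $t\in\cH_G\otimes R$ have image zero in $\T$. Then the composite of
$C_c\to C$ with $t$ is zero. After base change along the surjection
$R\to A$, we find that $t$ kills the image of the first map in
\[
 H^9_c(X_G,A)_\gm\longrightarrow H^9(X_G,A)_\gm\longrightarrow
 H^9(\partial X_G,A)_\gm\longrightarrow H^{10}_c(X_G,A)_\gm=0 .
\]
The second term is torsion-free, so $t$ kills the saturation of this
image. Hence $t$ kills the torsion in $H^9(\partial X_G,A)_\gm$.
Proposition~\ref{prop:torsion} gives $\lambda_G(t)\in\gm_A^e$.
\end{proof}

\section{Selmer groups}\label{sec:sel}
\subsection{Selmer complexes}
Let $F$ be $\Q$ or $K$. For a representation $W$ of $\rG_{F,S}$ with a
given local quotient $W^-$ at each place above $p$, put
\[
 \Sel^S(F,W)=\ker\Bigl(H^1(\rG_{F,S},W)\longrightarrow
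 \prod_{v\mid p}H^1(F_v,W^-)\Bigr).
\]
For twists of $V$ or of its dual we use the ordinary quotient. For a
character we take $W^-=W$.

In this subsection $f$ is any ordinary newform of weight $k\geq2$ whose
level is supported on $S$. Let $C(f)$ be the mapping fibre of
\[
 R\Gamma\bigl(\rG_{\Q,S},T\otimes\Lambda(\bxi^{-1})\bigr)\longrightarrow
 R\Gamma\bigl(\Q_p,T^-\otimes\Lambda(\bxi^{-1})\bigr).
\]
It is perfect and commutes with base change \cite{Nekovar}. At every
character of $\Gamma$ its $H^0$ and $H^3$ vanish, by the irreducibility
of $V$ and Poitou--Tate duality. Its Euler characteristic is zero since
$V$ is odd. Thus $C(f)[1/p]$ is represented by a square matrix in degrees
$1$ and $2$. Let $\cF^S(f)\in\Lambda[1/p]$ be its determinant.

\begin{lemma}\label{lem:selmer}
\begin{enumerate}
\item Every branch of $\cF^S(f)$ is nonzero.
\item For all $e$, the $A$-module
$\Sel^S(\Q,V\otimes(A/\gm_A^e)(\bxi^{-1}))$ has length at most
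$\ord_{\xi_0}\cF^S(f)$.
\item Conjecture~\ref{conj:main} holds for $f$ if and only if $\cF^S(f)$
and $\cL^S(f)$ generate the same ideal of $\Lambda[1/p]$.
\end{enumerate}
\end{lemma}
\begin{proof}
For all but finitely many $\psi$ of finite order, $H^1$ of the
specialization at $\psi$ is the Bloch--Kato Selmer group of
$V\otimes\psi^{-1}$. It vanishes for almost all $\psi$ by
\cite[Theorem~14.2]{Kato} and \cite{Rohrlich}. This proves (1). The
module in (2) is a quotient of the kernel of our matrix modulo $\gm_A^e$,
which gives the bound.

For (3), we work up to groups of bounded exponent. By Shapiro's lemma,
$C(f)\otimes^{\mathbf L}\Lambda^\vee$ is the analogous complex for $V/T$
over $\Q(\mu_{p^\infty})$. By (1), its $H^2$ vanishes and the dual of its
$H^1$ has characteristic series $\cF^S(f)$. This $H^1$ is an extension of
the strict imprimitive Selmer group by the local invariants of $V^-/T^-$.
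Greenberg's imprimitive Selmer group contains the strict one, with
quotient the unramified local cohomology of $V^-/T^-$, since $H^2=0$.
These two local groups are the kernel and cokernel of Frobenius minus
one, so their duals have the same characteristic ideal. Thus $\cF^S(f)$
is the characteristic series of Greenberg's imprimitive Selmer group. By
\cite[Corollary~2.3 and Proposition~2.4]{GV}, it differs from that of
$X(f)$ by the Euler factors at $S'$.
\end{proof}

\subsection{Construction of Selmer classes}
\begin{thm}\label{thm:lower}
If $f$ is an admissible member, then for every $\xi_0$,
\[
 \ord_{\xi_0}\cL^S(f/K)\leq
 \ord_{\xi_0}\cF^S(f)+\ord_{\xi_0}\cF^S(f\otimes\varepsilon_K).
\]
\end{thm}
\begin{proof}
Let $e$ be the left side; we may assume that $e>0$. Write $\chi_0$ for
$\chi$ modulo $\gm_A$. In addition to (a) and (b), we require of $\eta$
that
\begin{equation}\label{eq:auxsel}
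 \Sel^S(K,\chi_0^*\chi_0^{-1})=0,\qquad
 \Sel^S(K,\rho^*\otimes\chi_0^{-1})=0.
\end{equation}
Both representations are fixed ones twisted by $\eta^{-2}$, so each
condition excludes only finitely many $\eta$. For the first, this is
because the Iwasawa module of $K(\mu_{p^\infty})$ unramified outside $S'$
is torsion. For the second, $V^\vee$ is a twist by a character of
$\Gamma$ of the representation of an ordinary newform, and we apply
Lemma~\ref{lem:selmer}(1),(2) to this form and its twist by
$\varepsilon_K$.

Let $J$ be the kernel of $\T\to A/\gm_A^e$ in
Theorem~\ref{thm:congruence}. Modulo $J$, the pseudocharacter $D$ is the
trace of $\chi\oplus\rho\oplus\chi^*\oplus\rho^*$. The four summands are
absolutely irreducible and distinct over the residue field $E$. By
\cite[Theorem~1.4.4]{BC}, $\cR\otimes\T$ is a generalized matrix algebra,
with finite $\T$-modules $\cA_{ij}$ indexed by pairs of summands. For
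$i\neq j$ we have $\cA_{ij}\cA_{ji}\subset J$
\cite[Proposition~1.5.1]{BC}. For $i\neq\chi$, put
\[
 \cA'_{i\chi}=\sum_{j\neq i,\chi}\cA_{ij}\cA_{j\chi}.
\]
For $1\leq a\leq e$ and $\bar A=A/\gm_A^a$, there is an injection
\cite[Theorem~1.5.5]{BC}
\begin{equation}\label{eq:BC}
 \Hom_\T(\cA_{i\chi}/\cA'_{i\chi},\bar A)\hookrightarrow
 H^1(\rG_{K,S},i\otimes\chi^{-1}\otimes\bar A).
\end{equation}
The extensions in its image are $\cR$-modules, and hence are continuous.

\emph{Step 1: the image of \eqref{eq:BC} lies in the Selmer group.}
Let $0\to i\to W\to\chi\to0$ be such an extension. At either prime above
$p$, \eqref{eq:ordinary} gives a filtration
$0=W_0\subset\dots\subset W_6=W$ stable under the decomposition group.
The action on $W_r/W_{r-1}$ is by the $r$th character of
\eqref{eq:order} or \eqref{eq:orderbar}. These characters are distinct
modulo $\gm_A$. In both lists $\chi$ is third, and the character of the
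local quotient $i^-$ comes after it. Thus $W_3$ maps onto $\chi$, and
$W_3\cap i$ maps to zero in $i^-$. The pushout of $W$ to $i^-$ therefore
splits locally.

\emph{Step 2: $\cA_{i\chi}=\cA_{i\rho}\cA_{\rho\chi}$ for
$i=\chi^*,\rho^*$.}
Take $a=1$. Step 1, \eqref{eq:auxsel}, and Nakayama's lemma give
$\cA_{i\chi}=\cA'_{i\chi}$ for these two values of $i$. If
$\{i,j\}=\{\chi^*,\rho^*\}$, substituting one equality into the other
gives
\[
 \cA_{i\chi}=\cA_{i\rho}\cA_{\rho\chi}+\cA_{ij}\cA_{ji}\cA_{i\chi},
\]
and Nakayama's lemma proves the claim. In particular,
$\cA'_{\rho\chi}\subset J\cA_{\rho\chi}$.

\emph{Step 3: $\cA_{\rho\chi}$ is supported on every component of $\T$.}
Suppose that it vanishes at a minimal prime $\gq$. By Step 2, so does
every $\cA_{i\chi}$ with $i\neq\chi$. Then
$\cA_{\chi i}\cA_{i\chi}\subset\gq$, and the $\chi$-entry is an algebra
homomorphism $\tilde\chi:\cR\to\T/\gq$ lifting $\chi_0$. By
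\eqref{eq:ordinary} and the distinctness of the six characters,
$\tilde\chi$ equals $\tilde\delta_3$ at $\gp$ and $\tilde\delta_4^*$ at
$\bar\gp$. Its image is finite over a component of $\T^\circ$. We may
therefore specialize it above a cuspidal point at which the
$\tilde\delta_r$ have exponents $h_r$ with $h_3-h_4>5$.

The specialization is an algebraic Hecke character with exponents $h_3$
and $-5-h_4$. Its value at geometric Frobenius above a split prime
$\ell\notin S$ has absolute value $\ell^{(5-h_3+h_4)/2}$. This value is
$\ell^{5/2}$ times a Satake parameter of the cusp form. But the Satake
parameters of a unitary representation of $\GL_6(\Q_\ell)$ have absolute
value at least $\ell^{-5/2}$, a contradiction.

Since $\T$ is reduced, Step 3 shows that the Fitting ideal of
$\cA_{\rho\chi}$ is zero. So is that of
$\cA_{\rho\chi}/J\cA_{\rho\chi}$ over $A/\gm_A^e$, and this module has
length at least $e$. By Steps 1 and 2 with $a=e$, its dual embeds in
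\[
 \Sel^S\bigl(K,V\otimes(A/\gm_A^e)(\bxi^{-1})\bigr).
\]
This is the direct sum of the corresponding groups over $\Q$ for $f$ and
$f\otimes\varepsilon_K$. Lemma~\ref{lem:selmer}(2) completes the proof.
\end{proof}

\section{The main conjecture}\label{sec:mc}
\subsection{Admissible members}
\begin{thm}[Kato]\label{thm:kato}
For every ordinary newform $f$ of weight $k>2$ and level supported on
$S$, the element $\cF^S(f)$ divides $\cL^S(f)$ in $\Lambda[1/p]$.
\end{thm}

For level prime to $p$, this is \cite[Theorem~17.4]{Kato}, with the Euler
factors at $S'$ removed from both sides. Its deduction in
\cite[\S17.13]{Kato} uses Theorems~12.4, 12.5, and~16.6 of that paper,
which hold at every level, and applies equally when $p$ divides the
level; see also \cite[\S5.1]{EPW}. The local $H^2$-term in Theorem~12.5
vanishes after inverting $p$, because an ordinary form of weight $k>2$ is
a principal series at $p$.

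\begin{cor}\label{cor:admissible}
If $f$ is an admissible member, then $\cF^S(f)$ and $\cL^S(f)$ generate
the same ideal of $\Lambda[1/p]$.
\end{cor}
\begin{proof}
Apply Theorem~\ref{thm:kato} to $f$ and $f\otimes\varepsilon_K$. At each
$\xi_0$, the sum of the two resulting inequalities is opposite to that of
Theorem~\ref{thm:lower}. Hence both are equalities.
\end{proof}

\subsection{Arbitrary weight}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f_0$ be an ordinary newform of weight $k_0\geq2$, and take the Hida
family of Section~\ref{sec:an} to pass through it. Let $z_0$ be the
corresponding point of the rigid curve attached to $\I$. As $p$ is odd,
there are odd integers $k_n\to\infty$ with $k_n\equiv k_0\pmod{p^n}$. The
weight map is finite and flat. So there are members $f_n$ of weight
$k_n$, with the same wild nebentypus as $f_0$, whose points $z_n$
converge $p$-adically to $z_0$. All but finitely many of them are
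admissible.

Fix $\xi_0$. Let $\mathcal U$ be a small affinoid neighbourhood of $z_0$
and $\mathcal D$ a small closed disc around $\xi_0$. Over $\mathcal U$
the Galois representation, its ordinary line, and its quotient are free.
The Selmer complex over $\mathcal U\times\mathcal D$ is perfect and
commutes with base change. After shrinking, it is given by a square
matrix, whose determinant $\cF$ specializes at $z_n$ to $\cF^S(f_n)$ up
to a unit on $\mathcal D$.

On the analytic side, the ordinary modular symbols of each sign are
locally free of rank one at arithmetic points. A generator near $z_0$
gives the Mazur--Kitagawa function \cite{Kitagawa,GS}. Removing the Euler
factors at $S'$, we obtain an analytic function $\cL$ on
$\mathcal U\times\mathcal D$ that specializes at $z_n$ to a nonzero
constant multiple of $\cL^S(f_n)$. Both assertions include $n=0$.

Neither $\cF(z_0,\cdot)$ nor $\cL(z_0,\cdot)$ is identically zero. Shrink
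$\mathcal D$ so that neither has a zero other than $\xi_0$. The number of
zeros of a nonzero analytic function on a closed disc is unchanged by a
sufficiently small perturbation. For large $n$, the functions
$\cF(z_n,\cdot)$ and $\cL(z_n,\cdot)$ therefore have exactly
$\ord_{\xi_0}\cF^S(f_0)$ and $\ord_{\xi_0}\cL^S(f_0)$ zeros in
$\mathcal D$. These numbers are equal by Corollary~\ref{cor:admissible}.
Since $\xi_0$ was arbitrary, Lemma~\ref{lem:selmer}(3) proves the
theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Part (1) follows from Weierstrass preparation. In (2), put
$\xi=\epsilon^{k/2-1}\psi$. Then $\cL^S(f)$ vanishes at $\xi$, and so
does $\cF^S(f)$. Thus the specialization of $C(f)$ at $\xi$ has nonzero
$H^1$. By purity, the local cohomology of $V\otimes\xi^{-1}$ vanishes at
$S'$, and the ordinary condition at $p$ agrees with that of Bloch and
Kato. Hence this $H^1$ is the Bloch--Kato Selmer group.
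\end{proof}

\end{document}
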